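# Transverse foliations and pseudo-Anosov flows without perfect fits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the taut foliations that are almost transverse to a given pseudo-Anosov flow without perfect fits. This proves the Calegari–Thurston conjecture for every taut foliation with the Euler class of a fibration. We also disprove the uniqueness conjecture of Landry, Minsky and Taylor.

## 1. Introduction

Landry, Minsky and Taylor [LMT1] determined which compact surfaces are almost transverse to a pseudo-Anosov flow. We apply their ideas to two problems about foliations.

**Existence.** Calegari and Thurston conjectured that every taut foliation of a closed hyperbolic 3-manifold is almost transverse to a pseudo-Anosov flow (see [MZ, Conjecture 0.3]). This is known for ℝ-covered foliations [Cal00, Fen02] and for finite depth foliations (Gabai–Mosher, Landry–Tsang). For Calegari's results on foliations with branching, see [Cal07].

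Now suppose the foliation has the Euler class of a fibration. Nakayama [Nak] classified certain transversely affine examples. Gabai and Yazdi [GY] showed that the plane field is homotopic to that of a taut foliation having the fiber as a leaf. We control the foliation itself, with no assumption on its depth, branching or transverse regularity.

**Theorem A.** *Let M be a closed oriented hyperbolic 3-manifold fibering over the circle, with fiber S and pseudo-Anosov suspension flow φ. A coorientable taut foliation 𝓕 is almost transverse to φ, up to isotopy, if and only if ⟨e(T𝓕),[S]⟩ = ±χ(S).*

This follows from a general criterion.

**Theorem B.** *Let φ be a pseudo-Anosov flow without perfect fits on a closed oriented hyperbolic 3-manifold, with orbit space O. A coorientable taut foliation 𝓕 is almost transverse to φ, up to isotopy, if and only if some universal circle of 𝓕 admits an equivariant monotone map onto ∂O.*

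The "only if" direction is the main theorem of [LMT2]. The converse is new.

**Uniqueness.** Conjecture 1.4 of [LMT2] concerns a non-ℝ-covered taut foliation of an atoroidal manifold that is almost transverse to a pseudo-Anosov flow without perfect fits. It asserts that no other pseudo-Anosov flow is almost transverse to it. Following Huang's work in depth one [Hua], Landry and Taylor [LT] recently proved this for all finite depth foliations. We show that it is false in general.

**Theorem C.** *There is a closed hyperbolic 3-manifold with a cooriented, non-ℝ-covered taut foliation that is transverse both to a singular pseudo-Anosov flow without perfect fits and to an Anosov flow.*

Theorem C settles the uniqueness conjecture. We do not prove the existence conjecture in full.

**Method.** In [LMT1, §§4, 7, 8], a transverse surface is recovered from its *shadow* in the orbit space, and the necessary blowup is the tree dual to an arc system. (Shadows go back to Cooper–Long–Reid and Fenley.) We construct shadows and trees before any transversality is known, and then rebuild the foliation from them. Theorem C uses a second idea of [LMT1]: perfect fits can be tested after drilling out the singular orbits. Its proof, in §7, is independent of §§3–6.

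## 2. Background

Write G = π₁M. A flow is *transverse* to a foliation if there are charts with horizontal leaves and vertical orbits. The leaves can then be smoothed in flow boxes. *Almost transverse* means transverse to a dynamic blowup, which replaces each singular point of O by a finite tree [LMT1, §3].

### Foliations

See [Cal07] for the following facts. An unqualified "leaf" means a leaf of the lift of 𝓕 to M̃. Leaves are uniformly properly embedded planes. They are hyperbolic in a Candel metric, and each has a positive and a negative side.

The leaf space 𝓛 is a simply connected oriented 1-manifold, possibly non-Hausdorff. Two leaves are joined by a *broken path*: a finite sequence of monotone segments, the end of each being non-separated from the start of the next. Every intermediate leaf on this path separates the two given leaves. An open subset of 𝓛 is connected exactly when it contains the broken paths between its points. By tautness, any leaf has translates above and below any other.

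A *universal circle* is a circle D with a G-action and monotone maps π_λ: D → ∂λ, equivariant and jointly continuous. A *gap* of λ is a maximal open arc on which π_λ is constant, and core(λ) is the complement of the gaps. If λ and μ are incomparable, core(μ) is required to lie in the closure of one gap of λ. Universal circles exist [CD], and their Euler class is e(T𝓕) [BH, §7].

For x ∈ λ, let ν_x be the pullback by π_λ of the visual probability measure at x. It is nonatomic and has support core(λ). It is equivariant and weakly continuous in x ∈ M̃. Directly from the definition:

**(V)** If x_n ∈ λ tends to ξ ∈ ∂λ, every limit of ν_{x_n} is supported on the endpoints of π_λ⁻¹(ξ). If the approach is along a geodesic, both endpoints receive positive mass.

### Flows

Let φ be as in Theorem B and put C = ∂O. We use the following results of Fenley [Fen12].

**(F1)** O ∪ C is a closed disc. Distinct ends of stable or unstable leaves have distinct endpoints in C. A stable and an unstable leaf meet at most once.

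**(F2)** Glue two copies of this disc along C. Collapse the closed stable leaves in the upper copy and the closed unstable leaves in the lower copy. This decomposition is upper semicontinuous and cellular, and its quotient is equivariantly the sphere at infinity S². Call the quotient map q; it has degree ±1. The orbit over p runs from z⁻(p) to z⁺(p), the images of the lower and upper copies of p.

**(F3)** The rays at a periodic point cut C into open *quadrants*. Let g be the least forward power of the closed orbit that fixes every ray. Then g moves each quadrant from its unstable endpoint toward its stable endpoint, with no interior fixed point.

Thus f = q|C is a finite-to-one surjection. Its nontrivial fibers are the endpoint sets of stable and unstable leaves.

A *slice* is a properly embedded line in a stable or unstable leaf. It bounds two closed *half-planes* and *spans* their ideal arcs. By (F2) and local product structure, the following holds in O and in every blowup.

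**(F4)** A proper, nondegenerate limit of arcs spanned by stable slices is spanned by a stable slice, and likewise for unstable slices. If half-planes contain points p_n → p, then a subsequence of their arcs converges to C or to the arc of a half-plane containing p.

Call c ∈ C *generic* if f⁻¹(f(c)) = {c}. The action on C is minimal [LMT2]. Together with (F3), this shows that the points lying in arbitrarily short open arcs of both spanned types form a dense G_δ. Such points are generic, so generic points are dense.

## 3. Gaps and their sides

In §§3–5 we assume that m: D → C is equivariant and monotone.

**Lemma 1.** *Every π_λ factors through m. Hence C is itself a universal circle for 𝓕.*

*Proof.* Let J be a nondegenerate fiber of m, and put Z = {x : ν_x(J) ≥ 1/2}. Distinct translates of J are disjoint, and the measures ν_x are uniformly nonatomic for x in a compact set. So a compact set meets gZ for only finitely many arcs gJ. Therefore Stab(J) acts cocompactly on Z. This stabilizer fixes f(m(J)), so it is trivial or cyclic, and Z lies within bounded distance of a geodesic.

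If π_λ(J) were nondegenerate, Z would contain a hyperbolic half-plane of λ. That half-plane has exponential growth and is uniformly properly embedded, a contradiction. ∎

From now on D = C. Let Λ_λ ⊂ S² be the limit set of λ.

**Lemma 2.** *Every gap is spanned by a slice. The inclusion of λ extends continuously to ∂λ by a map e_λ satisfying e_λπ_λ = f on core(λ). In particular, Λ_λ = f(core(λ)).*

For foliations already known to be almost transverse, compare [FLT].

*Proof.* Suppose x_n → z ∈ S². Pass to a subsequence and write x_n = g_n y_n with y_n → y. We may assume that g_n converges to the constant z, locally uniformly off one point. Since f_*ν_y is nonatomic, f_*ν_{x_n} → δ_z.

Apply this to points x_n ∈ λ tending to ξ. By (V), z is the image of an endpoint of π_λ⁻¹(ξ). Geodesic approach shows that both endpoints have the same image. The claims follow from (F2). ∎

Each gap is therefore of *stable* or *unstable* type. Each point of S² ∖ Λ_λ lies on a definite side of λ.

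**Lemma 3.** *For a gap J of λ, the nonempty set f(J) ∖ Λ_λ lies on one side of λ, called the side of J. Two gaps of λ have the same side exactly when they have the same type. Among leaves having both types, the type on the positive side is always the same.*

*Proof.* The set contains the images of the generic points of J.

In the sphere of (F2), modify the equator C by replacing each stable gap with its upper slice and each unstable gap with its lower slice. The resulting loop j satisfies qj = e_λπ_λ. Up to a common additive constant, j winds 0 times about points of stable gaps and once about points of unstable gaps.

For z ∉ Λ_λ, the connected set q⁻¹(z) misses j. So differences of winding numbers of e_λ are those of j multiplied by deg q. Finally, the difference between the winding numbers of e_λ about z and z′ is the algebraic intersection number of λ with the geodesic joining them. None of the orientation conventions depends on λ. ∎

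For an open arc W ⊂ C, put

T(W) = {μ ∈ 𝓛 : core(μ) ∩ W ≠ ∅}.

This set is open by continuity of ν, and nonempty by minimality.

**Lemma 4.** *If J is a gap of λ, every leaf in T(J) lies on the side of J. Consequently every T(W) is connected.*

*Proof.* By symmetry, suppose J is stable and on the negative side.

*Step 1: leaves above λ.* Suppose μ > λ and μ ∈ T(J). The limit set of μ misses the negative side of λ, so

f(core(μ) ∩ J) ⊂ Λ_λ ⊂ f(C ∖ J). (1)

Thus core(μ) ∩ J has no generic points, and J contains infinitely many gaps of μ. Only one stable leaf joins J to C ∖ J. By (1), all but finitely many of these gaps are therefore unstable. Their generic points map to the negative side of λ, and hence to the negative side of μ. So λ has a stable gap on its negative side, while μ has an unstable one.

We next find a leaf with both types of gap. Choose x_n ∈ μ with ν_{x_n}(J) → 1, and g_n ∈ G with g_n x_n → y. Let μ′ be the leaf through y. We may assume that the arcs g_n(C ∖ J) converge to a set K, and then ν_y(K) = 0.

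Every point of core(μ′) ∖ K is a limit of points of g_n(core(μ) ∩ J). By (1), its image lies in f(K). Since f is finite-to-one, K is a nondegenerate arc, and by (F4) it is spanned by a stable slice. Hence all but finitely many points of core(μ′) are joined to K by unstable leaves.

The gap of μ′ containing the interior of K cannot be unstable, because infinitely many unstable leaves cross its slice. On the other hand, core(μ′) is nowhere dense, and all but finitely many of its infinitely many gaps are unstable. So μ′ has both types.

Thus S² ∖ Λ_{μ′} has points on both sides of μ′. Every leaf lies between two translates of μ′, so every leaf has gaps on both sides. By Lemma 3, every leaf then has the same type on its negative side. This contradicts what we found for λ and μ.

*Step 2: any μ on the positive side.* The broken path gives leaves λ = λ₀, …, λ_k = μ. Each λ_{i+1} is a limit of leaves comparable to λ_i, and lies on the side of λ_i away from the negative side of λ.

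Suppose J misses core(λ_i). The generic points of J show that the gap of λ_i containing J is on the side away from λ_{i+1}. By Step 1 and openness of T(J), the arc J misses core(λ_{i+1}). Induction gives μ ∉ T(J).

Finally, if λ ∉ T(W), then W lies in a gap of λ, so λ does not separate T(W). Thus T(W) contains all broken paths between its points. ∎

## 4. The blowup and the shadows

Fix a singular point p. Let Q_i, for i ∈ ℤ/2n, be its quadrants, and let g be as in (F3). Put

A(λ) = {i : λ ∈ T(Q_i)}.

Regard the indices as the vertices of a convex 2n-gon.

**Lemma 5.** *The sets A(λ) with at least three elements span the cells of a dissection of this polygon. Consecutive vertices of each cell have opposite parity. Every other A(λ) is a vertex, a side, or a diagonal of the dissection. The leaves giving any one cell form an open interval on which g has no fixed point.*

*Proof.* **Parity.** Suppose A(λ) is not contained in an adjacent pair. A maximal run of missing quadrants lies in a gap J, say a stable one. The closure of J contains a stable endpoint of p. If the slice of J were not in the stable leaf of p, then J would contain all those endpoints, and A(λ) would lie in an adjacent pair.

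So the slice passes through p, and J is exactly the run. In particular, the run has even length. If A(λ) is a nonadjacent pair, its two runs have opposite types, since they abut opposite ends of one quadrant.

**Intervals.** For |A| ≥ 3, suppose T_A = ⋂_{i∈A} T(Q_i) is nonempty. It is open, connected and g-invariant. It is also totally ordered, because the cores of incomparable leaves cannot both meet three disjoint open arcs.

If g fixed λ ∈ T_A, it would be a nontrivial isometry of λ fixing three ideal points. So g has no fixed point in the interval T_A, which therefore has no proper nonempty invariant subinterval. It follows that A(λ) is constant on T_A.

**No crossings.** Let A = A(λ) have at least three elements, and let μ ∉ T_A. Let κ be the first leaf outside T_A on the broken path from λ to μ. It lies in the closure of T_A, so A(κ) ⊂ A. The preceding paragraph gives |A(κ)| ≤ 2.

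By Lemma 4, a gap of κ that meets core(λ) misses core(μ). If A(κ) lies in an adjacent pair, all other quadrants lie in one such gap, so A(μ) ⊂ A(κ). Otherwise the two runs of κ have opposite sides, and only one of them meets core(λ). Then A(κ) is a side of the polygon spanned by A, and A(μ) lies on or beyond that side. In both cases the hull of A(μ) misses the interior of the hull of A.

**Covering.** Every open subset of 𝓛 has H₁ = 0. By Mayer–Vietoris, the connected sets T(Q_i) therefore intersect like subtrees of a tree. Every cycle of length at least four in their intersection graph has a chord, and three sets that meet pairwise have a common point.

Lemma 4, applied to the arc formed by Q_i and Q_{i+1}, shows that consecutive sets meet. So the intersection graph contains a triangulation of the polygon, and each triangle lies in some A(λ). The cells thus cover the polygon. The remaining assertion follows from the absence of crossings. ∎

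Replace p by the tree dual to this dissection. It has a vertex v for each cell A_v and an edge for each diagonal. The ray between Q_i and Q_{i+1} is attached to the cell having that side.

The parity condition says that the diagonals form a coherently cooriented arc system, and the construction is equivariant. By [LMT1, §4.2] it defines a dynamic blowup φ♯, with orbit space O♯. Along the boundary of each quadrant, orbits move from the stable ray toward the unstable ray.

For a gap J, let H_J ⊂ O♯ be its half-plane. Define

- the *shadow* Ω_λ = O♯ ∖ ⋃ H_J, where J runs over the gaps of λ;
- I_p = {λ : p ∈ Ω_λ};
- X = {(p,λ) : p ∈ Ω_λ} ⊂ O♯ × 𝓛.

**Lemma 6.** *The half-planes of distinct gaps of λ are disjoint, and Ω_λ is an open disc. It meets a tree in the open star of v if A(λ) = A_v, in the dual open edge if A(λ) is a diagonal, and otherwise not at all. The set X is open, and X → O♯ is a bundle with fibers the oriented open intervals I_p.*

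*Proof.* The slices of distinct gaps have distinct, unlinked endpoints, so they could meet only in a tree. A half-plane meeting a tree has two whole quadrants in its arc.

If A(λ) lies in an adjacent pair, only one gap has this property, and its half-plane contains the tree. Otherwise the relevant gaps are the runs cut off by diagonals. Each corresponding half-plane meets the tree in the closed branch beyond the dual edge. This proves disjointness and the description inside trees. By (F4), the half-planes are locally finite and X is open. Hence Ω_λ is a disc.

Incomparable leaves have gaps whose closures cover C. The corresponding half-planes cover O♯, so the two shadows are disjoint. Thus I_p is totally ordered.

Suppose λ < κ < μ with λ, μ ∈ I_p. If p ∈ H_J for a gap J of κ, then both λ and μ lie in T(J), contrary to Lemma 4. So I_p is an interval.

For p in a tree, I_p is nonempty by construction. For p on a ray of a tree, it is nonempty by openness and equivariance. Any other p has four quadrants, and the covering argument of Lemma 5 gives a core meeting two opposite ones. That leaf belongs to I_p.

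Finally, X is Hausdorff because each I_p is an interval, and its projection is locally a product. Patching fiberwise measures with a partition of unity gives bundle charts. ∎

## 5. Proof of Theorem B

We will identify X with M̃. First we must match the ends of I_p with the ends of the orbit over p.

Let O° be the connected set of nonsingular points of O, viewed also as the complement of the trees in O♯. For p ∈ O°, apply π_λ to the endpoints of the stable leaf of p and take their convex hull in λ. Do the same for the unstable leaf. Let B(p,λ) be the intersection of the two hulls.

Equivalently, x ∈ B(p,λ) when every complementary arc of each of the two endpoint sets has ν_x-measure at most 1/2. By (F2), the set

Y = {(p,x) : x ∈ B(p,λ) for the leaf λ through x}

is closed in O° × M̃.

**Lemma 7.** *The natural map from Y to X|O° is a proper surjection with connected fibers. For a suitable coorientation of 𝓕, the sets B(p,λ) tend to z⁺(p) at the top end of I_p and to z⁻(p) at the bottom end.*

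*Proof.* Work in O. Suppose the closure of a gap J contains both a stable and an unstable endpoint of p. We claim that p ∈ H_J. Say J is stable and p ∉ H_J. Then the stable leaf of p contains the slice of J. The unstable leaf of p meets that stable leaf only at p, so it cannot reach H_J, a contradiction.

If p ∈ Ω_λ, the two hulls therefore have disjoint, linked vertex sets. Their intersection is nonempty, compact and convex. Upper semicontinuity of the vertex sets makes the compactness locally uniform in (p,λ).

Suppose instead that p ∈ H_J, with J stable, and that both hulls are nonempty. Then p lies on the slice of J, in a singular stable leaf. Outside H_J, the unstable leaf is attached at p and the stable leaf at its singular point. So outside the closure of J, all endpoints of one type precede those of the other. By the claim and Lemma 6, no second gap identifies endpoints of different types. Hence B(p,λ) is empty. This proves the first assertion.

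For (p,x) ∈ Y, the point x is uniformly close to the geodesic from z⁻(p) to z⁺(p). To see this, translate x into a fixed compact set. Both endpoint sets of p then have diameter bounded below. If p could tend to C, we would obtain a stable and an unstable leaf with a common endpoint, contrary to (F1).

Let η(p,x) be the signed position of the projection of x to this geodesic, measured from the projection of a fixed base point. Then (p,η): Y → O° × ℝ is proper.

Over a small closed disc in O°, the set where |η| ≤ N therefore lies between two sections of X. The parts of X above and below these sections have connected preimages in Y. Thus η tends to +∞ or −∞ at each end of I_p, with signs locally constant in p, and hence constant. At a regular periodic point, equivariance makes η unbounded in both directions. So the two signs differ, and we choose the coorientation accordingly. ∎

**Lemma 8.** *Let v be a vertex of a tree and let λ ∈ I_v. Suppose that p = v, or that p lies on an edge or ray whose orbits are forward asymptotic to the orbit of v. Then gⁿλ tends to the top end of I_p as n → ∞. The symmetric statement holds in backward time.*

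*Proof.* **Rays.** Let p lie on the stable ray between Q_i and Q_{i+1}, with endpoint s. Let u and u′ be the other endpoints of these two quadrants. Let j follow i+1 in A_v, and let s′ be the stable endpoint of Q_j.

By parity and |A_v| ≥ 4, each of the four arcs cut out by u, s, u′, s′ meets core(λ). By (F3), the unstable leaf of g⁻ⁿp has endpoints tending to u and u′. So for large n there are points x_n ∈ B(g⁻ⁿp,λ) converging to the crossing of the geodesics determined by (s,s′) and (u,u′).

The points gⁿx_n ∈ B(p,gⁿλ) tend to z⁺(p). Lemma 7 gives the claim, and in particular g moves I_v upward. An unstable ray at v gives the backward claim and the same direction of motion.

**Edges.** Let p lie on the edge dual to {i,i′}, flowing from v′ to v. Then I_p = T(Q_i) ∩ T(Q_{i′}), and it contains the disjoint intervals I_v and I_{v′}.

Suppose gⁿλ converges to some κ ∈ I_p. Choose x_n ∈ gⁿλ converging to a point of κ. By (F3), a limit of the measures at g⁻ⁿx_n ∈ λ has atoms at the unstable endpoints u, u′ of Q_i, Q_{i′}. By (V), π_λ(u) = π_λ(u′). But one arc between u and u′ contains Q_i and Q_{i′}, and the other contains the remaining quadrants of A_v. Both arcs meet core(λ), a contradiction.

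So gⁿλ tends to an end of I_p. Symmetrically, g⁻ⁿλ′ tends to an end for λ′ ∈ I_{v′}. These ends differ because I_v and I_{v′} are disjoint. Thus g moves both intervals in the same direction. The tree is connected and some vertex has a ray, so this direction is always upward. ∎

**Proposition 9.** *There is an equivariant homeomorphism M̃ → X taking the φ♯-orbit over each p to {p} × I_p, preserving orientation.*

*Proof.* Write y_t for the lifted flow and p(y) for the projection to O♯. The space

E = {(y,λ) : λ ∈ I_{p(y)}}/G

is a bundle of oriented lines over M. Identify it with M × ℝ and call the second coordinate *height*. The flow Φ_t(y,λ) = (y_t,λ) preserves the order in the fibers.

*Height is unbounded below on every forward orbit.* A level M × {r} gives a continuous equivariant map L with L(y) ∈ I_{p(y)}. It suffices to find t_n → ∞ such that L(y_{t_n}) tends to the top of I_p, where p = p(y).

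Suppose the orbit returns at times t_n → ∞ to a compact subset of M missing the singular orbits and blown annuli. By Lemma 7 and compactness, B(p,L(y_{t_n})) stays within bounded distance of y_{t_n}. These points tend to z⁺(p), so L(y_{t_n}) tends to the top.

Otherwise the orbit is forward asymptotic to the orbit of a vertex v. Choose t_n so that g⁻ⁿy_{t_n} converges to a point y′ over v, and choose λ₀ ∈ I_v below L(y′). Then L(y_{t_n}) > gⁿλ₀ for large n, and Lemma 8 applies.

Symmetrically, height is unbounded above on every backward orbit.

*Uniformity.* Given r, every orbit starting sufficiently low stays below r forever. If not, a limit of first hitting points on M × {r} would have its whole backward orbit at height at most r. It follows that height tends to −∞ as t → ∞, locally uniformly on E. Likewise it tends to +∞ as t → −∞.

*Averaging.* Let χ be height truncated to [0,1], and define

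Θ(e) = ∫_ℝ (χ(Φ_t e) − 1_{t<0}) dt.

This function is continuous and satisfies Θ(Φ_s e) = Θ(e) − s. It maps each fiber onto ℝ and is strictly increasing there.

The zero set of Θ is therefore the graph of a continuous section L₀, and it meets each Φ-orbit exactly once. Thus t ↦ L₀(y_t) is an increasing bijection onto I_{p(y)}. The required homeomorphism is y ↦ (p(y), L₀(y)). ∎

The discs Ω_λ × {λ} now define a taut foliation 𝓕′ of M transverse to φ♯. Its leaf space is equivariantly 𝓛. It remains to show that 𝓕′ is isotopic to 𝓕.

Smooth the leaves and give both foliations Candel metrics. Local transversals, a partition of unity and leafwise barycenters give a continuous equivariant map taking each leaf into the corresponding leaf of the other foliation. Construct such a map in both directions.

By compactness of M, these maps are uniformly coarsely Lipschitz on leaves, and their compositions move points a bounded leafwise distance. They are therefore uniform leafwise quasi-isometries. By stability of quasigeodesics, their boundary homeomorphisms vary continuously with the leaf.

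The Douady–Earle extension [DE] sends circle homeomorphisms to disc homeomorphisms, continuously and naturally under isometries. Applying it in each leaf gives an equivariant homeomorphism carrying one foliation to the other. This descends to a homeomorphism of M homotopic to the identity, and hence isotopic to it [GMT]. Theorem B follows. ∎

## 6. Proof of Theorem A

The suspension flow has no perfect fits, and N = π₁S acts on C as a Fuchsian group.

Suppose ⟨e(T𝓕),[S]⟩ = ±χ(S), and let D be a universal circle of 𝓕. The action of N on D has extremal Euler number. By Matsumoto's theorem [Mat], it is semiconjugate to the Fuchsian action.

Since N is normal in G, its unique minimal set is G-invariant. Collapsing the complementary intervals gives a G-action on C extending the Fuchsian action of N.

There is only one such extension. For each g ∈ G, two extensions differ by an orientation-preserving homeomorphism commuting with N. Such a homeomorphism fixes all attracting fixed points of N, which are dense. Thus D → C is G-equivariant, and Theorem B applies.

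Conversely, if 𝓕 is almost transverse to φ, then C is a universal circle for 𝓕 [LMT2]. Its Euler number on S is ±χ(S). ∎

## 7. Proof of Theorem C

The notation in this section is independent of the preceding sections.

### Step 1. A surface

Take a graph with vertex set ℤ/5 and two oriented cycles, a: i → i+1 and b: i → i+2. Thicken it to an oriented surface in which the cycles cross at every vertex. Arrange that turning from a onto b is a left turn at 2, 3, 4 and a right turn at 0, 1.

Write i± for leaving i along a forward or backward. A path that always turns left visits

0+, 4+, 3+, 1+, 4−, 1−, 2−, 3−, 0−, 2+.

So there is one face, and it has 20 sides. Make it a regular right-angled hyperbolic 20-gon, with area 8π and center w. We obtain a hyperbolic surface Σ with χ(Σ) = −4, in which a and b are simple closed geodesics.

The dual cellulation has five squares. It gives a flat structure with one cone point w, of angle 10π. For c = a, b, the squares along c form a cylinder N_c = (ℝ/5ℤ) × [0,1]. Use coordinates (s,t), where s increases along c and t is the distance from the left boundary. Set

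τ_c(s,t) = (s+5t, t).

In the flat structure, τ_a and τ_b have derivatives (x,y) ↦ (x−5y, y) and (x,y) ↦ (x, y+5x). So the derivative of h = τ_bτ_a has trace −23. As in Thurston's construction [Thu], h is pseudo-Anosov. Its only singularity is w, with ten prongs.

### Step 2. The foliation

Let 𝓕₀ be the weak stable foliation of the geodesic flow on T¹Σ. It is transverse to the circle fibers, and we coorient it by counterclockwise rotation.

The closed orbit ĉ over c lies in a leaf L_c, which is the annular cover of Σ associated to c. The square complex is nonpositively curved, so N_c lifts to an embedded annulus in L_c with core ĉ. The leaves L_a and L_b are distinct.

Cut along both annuli, and glue each lower side to its upper side by τ_c. This gives a closed oriented manifold M with a cooriented foliation 𝓕. Fiber rotation becomes a flow φ transverse to 𝓕.

The pair (M,𝓕) depends only on the compactly supported isotopy classes of the twists in the leaves L_c. Indeed, such an isotopy extends to a leaf-preserving isotopy of a one-sided collar: factor it into isotopies supported in discs, and damp each one in a foliation box. We may therefore replace τ_c by a twist supported in an arbitrarily thin annulus near ĉ.

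### Step 3. The flow φ is pseudo-Anosov without perfect fits

Blow w up to its circle of flat directions ℝ/10πℤ. Over each closed square, the two lifted cylinders define distinct unit vectors, the *a-vector* and the *b-vector*. Two squares sharing an edge share one of these vectors along it. Hence the open counterclockwise arcs from the b-vector to the a-vector overlap in an arc along every edge.

Choose a continuous section σ lying in all these arcs. An orbit starting on σ is twisted by τ_a, then by τ_b, and then returns to σ. So the blown-up flow is the Fried blowup of the suspension of h.

Its boundary torus is the circle of directions times the fiber over w, reglued along arcs on which the fiber coordinate is constant. We recover (M,φ) by collapsing the circles of constant fiber coordinate. Thus φ is a Fried surgery on the suspension. The number of prongs at the new orbit is the intersection number of a collapsing circle with the unstable prong curves [LMT1, §3.3].

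Each twist moves flat directions counterclockwise through an angle in [0,π). The eigenvalues of h are negative, so h advances each unstable direction by exactly π. There is therefore a single unstable prong curve. It crosses ∂σ ten times while going once around the circle of directions, so its class is ∂σ + 10[fiber].

By Poincaré–Hopf, ∂σ winds χ(Σ) = −4 times around the fiber. The required intersection number is 10 − 4 = 6. So φ is a transitive pseudo-Anosov flow with one six-pronged singular orbit. In particular, 𝓕 is taut.

The flow φ and the suspension of h agree after their singular orbits are removed. By [LMT1, §3.5.1], perfect fits are detected in this common punctured flow, so φ has none. A singular pseudo-Anosov flow without perfect fits forces π₁M to be Gromov hyperbolic [Fen12]. By geometrization, M is hyperbolic.

### Step 4. A transverse Anosov flow

We tilt the geodesic flow as in [Fen05], and use a quadratic form as in the Handel–Thurston, Goodman and Foulon–Hasselblatt surgeries [FH].

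On T¹Σ = Γ∖PSL₂ℝ, take the standard left-invariant fields with

[X,S] = S, [X,U] = −U, [S,U] = 2X.

The fields X and S span T𝓕₀, and fiber rotation is (S−U)/2. So Y = X−U is positively transverse to 𝓕₀. Its flow multiplies U by eᵗ and S′ = S+2X−U by e⁻ᵗ. Write vectors modulo Y as uU + vS′.

Parametrize L_c by g_c exp(sX) exp(rS), so that ĉ is the curve r = 0. Then ∂_s = X+rS and ∂_r = S. The vector x∂_s + y∂_r has coordinates

u = (1−r)x − y, v = rx + y.

Represent each twist as (s,r) ↦ (s+θ(r), r), with θ smooth and monotone. Let θ′ be supported in a short interval about a small number r₀ ≠ 0. Both twists have the same sign, so we can choose one r₀ with rθ′(r) ≤ 0 for both.

Put k = ((1−r)/r)² on the two thin supporting annuli. If they are thin enough, log k is nearly constant on them. Using flow collars of fixed length, extend k to a positive function on T¹Σ with |Y log k| < 1.

The quadratic form 𝒬 = u² − kv² then has positive definite derivative along Y, namely

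2u² + (2 − Y log k)kv².

On the thin annuli,

𝒬 = −(y/r)·(2(1−r)x + (1−2r)y/r).

The gluing replaces x by x+θ′y. It therefore changes 𝒬 by −2(1−r)θ′y²/r, which is nonnegative.

So Y induces a smooth flow ψ on M, transverse to 𝓕. On its normal bundle there are constants c, c′ > 0 with

𝒬(Dψ₁ζ) − 𝒬(ζ) ≥ c|ζ|², |𝒬(ζ)| ≤ c′|ζ|².

The cone 𝒬 ≥ 0 is thus strictly invariant and exponentially expanded in forward time. The same holds for 𝒬 ≤ 0 in backward time. By the cone criterion, ψ is Anosov.

### Step 5. The foliation is not ℝ-covered

Fenley [Fen05] proved that a pseudo-Anosov flow transverse to an ℝ-covered foliation is either an ℝ-covered Anosov flow or *regulating*, meaning that every lifted orbit meets every lifted leaf. A closed orbit of a regulating flow acts freely on the leaf space. Since φ is singular, it suffices to find a closed φ-orbit freely homotopic into a leaf.

**The orbit.** Let P be the closed path that follows a from 1 to 2, and then b from 2 through 4 to 1. It turns left at both corners.

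We seek an orbit that τ_a moves from square 1 to square 2, and τ_b moves back. Let t_a and t_b be its t-coordinates in the two cylinders. Comparing positions within the two squares gives

5t_a = 1 + t_b − (1−t_b), 5t_b = 2 + t_a − (1−t_a).

The solution is t_a = 2/21, t_b = 5/21. It defines a closed orbit γ crossing both cylinders to the left of their cores.

Concentrate the twists near the cores, as in Step 2. The free homotopy class of γ is then represented by a loop γ′ in T¹Σ ∖ (â ∪ b̂). This loop consists of two fiber arcs and two leafwise arcs, at t = t_a and t = t_b.

Increasing t_a and t_b toward 1/2 homotopes γ′ in this complement. We may thus assume that its base points lie just to the left of P, and that it is arbitrarily close to the tangent lift of P, completed by a quarter turn at each corner.

**A convex strip.** The edge length ℓ of the 20-gon satisfies sinh²(ℓ/2) = cos(π/10). Hence

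sinh(ℓ/2) sinh ℓ > 2cos(π/10) > 1.

The two half-sides at a corner of a lift P̃ have lengths ℓ/2 and ℓ. By this inequality, they are adjacent sides of a right-angled pentagon.

Reflect this pentagon repeatedly in the perpendicular bisectors of the sides of P̃. We obtain a convex strip R, bounded by P̃ and by its axis α, which lies on the left. The quotient of R by the deck transformation of P consists of two pentagons and has area π.

No lift of a or b meets the interior of R while staying a positive distance from α. Such a lift would cut off a compact union of 20-gons. The interior of one of them, of area 8π, would then embed in the quotient of R. For the same reason, α is not a lift of a or b.

**The homotopy.** Each vector on the corresponding lift of γ′ determines a geodesic that meets the interior of R, has positive distance from α, and has α on its left. Translate the vector along the common perpendicular until it is tangent to α.

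This homotopy is equivariant. Each intermediate geodesic still meets the interior of R and has positive distance from α. So the homotopy avoids â ∪ b̂, and it ends in a closed orbit of the geodesic flow.

Choose the twist supports thin enough to miss this compact homotopy. Then γ is freely homotopic in M into a leaf of 𝓕. Hence 𝓕 is not ℝ-covered.

The flows φ and ψ are inequivalent, since only φ has a singular orbit. This proves Theorem C. ∎

Finite covers of M give infinitely many further examples.
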